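\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The energy-critical stochastic Schr\"odinger map equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger maps from the plane to the sphere, driven by a magnetic field that is white in time and smooth in space. First, we show that smooth data have unique maximal strong solutions. Second, for data and noise of any size, we show that a singularity can form only if a fixed amount of energy escapes to infinite frequency. Third, we bound the probability of blow-up by scale-invariant quantities. In particular, solutions of small energy are global with high probability when the total noise intensity is small. The proof uses a rescaling transform and a Lyapunov functional that couples a modified $H^3$ energy to a covariant interaction Morawetz functional. It needs no choice of gauge and no Strichartz estimate.
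\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We consider the stochastic Schr\"odinger map equation in its energy-critical dimension two,
\begin{equation}\label{eq:SSM}
 du=u\times\Delta u\,dt+u\times\circ\,dW,\qquad u(0)=u_0 .
\end{equation}
The unknown $u(t,\cdot)\colon\R^2\to\mathbb S^2\subset\R^3$ is the magnetization of a planar ferromagnet without damping, and $\circ$ denotes the Stratonovich product. The noise
\[
 W(t,x)=\sum_{k=1}^\infty\int_0^t h_k(s,x)\,d\beta_k(s)
\]
models a fluctuating magnetic field. The $\beta_k$ are independent real Brownian motions on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfying the usual conditions. We fix $Q\in\mathbb S^2$ and take deterministic data in
\[
 H^\infty_Q=\{u\colon\R^2\to\mathbb S^2:\ u-Q\in H^s\text{ for every }s\}.
\]

For $W=0$ the equation conserves the energy
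\[
 E(u)=\|\nabla u\|_{L^2}^2 ,
\]
and the scaling $u\mapsto u(\lambda^2t,\lambda x)$ preserves both the equation and $E$. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} proved that data in $H^\infty_Q$ of small energy have global smooth solutions. At large energy, smooth solutions can blow up \cite{MRR,Pe}.

With noise, the existing theory relies on Gilbert damping or is one-dimensional. For \eqref{eq:SSM} with space-dependent noise we know of no well-posedness result in dimension two or higher, and of no counterpart of \cite{BIKT}. There are two obstacles. The deterministic proof uses space-time norms in the caloric gauge, and under noise this gauge is itself rough in time. In addition, the noise changes the energy, so a theory restricted to small energy says nothing after the first exit from that regime.

We treat three questions for \eqref{eq:SSM}:
\begin{enumerate}
\item[(i)] existence and uniqueness of maximal smooth solutions;
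\item[(ii)] a blow-up criterion at the critical regularity, for large data;
\item[(iii)] lifespan bounds that involve no subcritical norm, and global existence at small energy.
\end{enumerate}

\medskip\noindent\textbf{Hypothesis (H).}
The $h_k\colon[0,\infty)\to H^\infty(\R^2;\R^3)$ are deterministic and measurable, and
\[
 \int_0^T\sum_k\|h_k(t)\|_{H^s}^2\,dt<\infty\qquad\text{for all } s,T<\infty .
\]

The first result is the local theory.

\begin{theorem}[LWP and blow-up alternative]\label{thm:LWP}
Assume (H) and let $u_0\in H^\infty_Q$. There are a stopping time $\tau^*>0$ and an adapted solution $u$ of \eqref{eq:SSM} with paths in $C([0,\tau^*);H^\infty_Q)$. Every local solution in the sense of Definition \ref{def:sol} is a restriction of $u$. Almost surely on $\{\tau^*<\infty\}$,
\[
 \limsup_{t\uparrow\tau^*}\|\nabla u(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

The main theorem replaces this subcritical alternative by a statement in the energy space. It requires no smallness of the data or the noise.

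\begin{theorem}[Energy gap at blow-up]\label{thm:gap}
There is an absolute constant $\ve_0\in(0,1)$ with the following property. Assume (H) and let $u_0\in H^\infty_Q$. Almost surely on $\{\tau^*<\infty\}$, there is a map $u^*\in Q+H^1$ such that $u(t)-u^*\to0$ in $L^2$ and weakly in $H^1$ as $t\uparrow\tau^*$. Moreover, $E(u(t))$ has a finite limit, and
\begin{equation}\label{eq:gap}
 \lim_{t\uparrow\tau^*}E(u(t))\ \ge\ E(u^*)+\ve_0^2 .
\end{equation}
\end{theorem}

Thus no singularity forms before the energy reaches $\ve_0^2$. At larger energy, none forms as long as the orbit is precompact in $\dot H^1$.

For the quantitative result, let $P_{\ge\mu}$ be the Fourier projection onto $\{|\xi|\ge\mu\}$, and set
\[
 \gamma(t)=\sum_k\big(\|h_k(t)\|_{L^\infty}^2+\|\nabla h_k(t)\|_{L^2}^2\big),\qquad
 \Gamma(T)=\int_0^T\gamma(t)\,dt .
\]
The quantity $\Gamma$ is invariant under the scaling of \eqref{eq:SSM}. We use the convention $e^{-c/0}=0$.

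\begin{theorem}[Lifespan and small energy GWP]\label{thm:life}
For every $M>0$ there is $c=c(M)>0$ with the following property. Assume (H), and let $u_0\in H^\infty_Q$ and $\mu\ge0$ satisfy
\[
 \|\nabla u_0\|_{L^2}\le M,\qquad \|P_{\ge\mu}\nabla u_0\|_{L^2}\le\ve_0/2 .
\]
Then
\begin{equation}\label{eq:life}
 \PP(\tau^*\le T)\le 2e^{-c/\Gamma(T)}\qquad\text{for all $T<\infty$ with }\mu^2T\le c .
\end{equation}
In particular, if $\|\nabla u_0\|_{L^2}\le\ve_0/2$, then \eqref{eq:life} holds for all $T$ with an absolute constant $c$, and
\[
 \PP(\tau^*=\infty)\ge1-2e^{-c/\Gamma(\infty)} .
\]
\end{theorem}

\begin{remark}
(i) No higher norm of the data or of the noise enters \eqref{eq:life}. The bound is uniform when $\nabla u_0$ ranges over a precompact subset of $L^2$. For time-independent $h_k$, solutions of small energy live for a time of order $1/\gamma$ with high probability.

(ii) For $W=0$ and $\mu=0$, Theorem \ref{thm:life} reduces to the two-dimensional global regularity theorem of \cite{BIKT}. Our proof does not use that theorem.

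(iii) We do not prove well-posedness for data that lie only in the energy space. We also do not determine the best value of $\ve_0^2$. The natural candidate is $8\pi$, the energy of a harmonic map of degree one.
\end{remark}

\subsection{Background and motivation}

\subsubsection{Deterministic Schr\"odinger maps}
Local smooth solutions were constructed in \cite{SSB,DW,Mc}. The covariant equations for the derivatives of the map were introduced into the well-posedness theory in \cite{CSU}. After \cite{BIKT}, smallness was relaxed to a critical Besov condition in work of Smith \cite{Sm}, Dodson \cite{Do} and Dodson--Marzuola \cite{DM}. Dodson--Smith \cite{DS} showed that an $L^4$-type space-time norm controls solutions below the harmonic map energy. See \cite{CH} for recent work on large data criteria.

Bilinear Morawetz estimates already play a central role in \cite{Sm,Do,DM}, where they are applied to frequency-localized fields. Related physical space arguments are used on periodic domains in \cite{TZ}.

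\subsubsection{Damped stochastic models}
With Gilbert damping the equation is parabolic. Martingale solutions were constructed in \cite{BGJ13}, and the one-dimensional problem is well-posed \cite{BGJ17,GHo}. In two dimensions, Hocquet \cite{Ho} extended Struwe's theory \cite{St} of the harmonic map heat flow to trace class noise. In Struwe's theory every singularity carries away a definite amount of energy. Theorem \ref{thm:gap} gives this conclusion in the absence of dissipation.

\subsubsection{Stochastic Schr\"odinger maps}
The closest earlier work on \eqref{eq:SSM} is that of Gussetti--Hofmanov\'a \cite{GH}. They construct stationary martingale solutions on an interval, for noise that is constant in space. Such noise acts by a global rotation and conserves the energy. Both properties fail when the $h_k$ depend on $x$.

\subsection{Novelties of the present work}

\subsubsection{A monotone functional}
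At frequency $\lambda$ the dispersive time scale is $\lambda^{-2}$, whereas the noise acts on times of order one. To compare the two we construct, for each large $\lambda$, a functional of $u(t)$ at a single time that is close to $\lambda^{-4}\|\nabla^3u\|_{L^2}^2$. Its derivative along the deterministic flow is bounded above uniformly in $\lambda$. It is a polynomial in $u$, so It\^o's formula applies to it directly.

The functional is a modified energy minus an interaction Morawetz functional. Energies built from $\partial_tu$ go back to \cite{SSB}; see also \cite{LG}. Interaction Morawetz functionals originate in \cite{CKSTT}, and we use a covariant form of the planar identities of \cite{PV,CGT}.

\subsubsection{Exact null structure}
The Morawetz functional controls Hermitian products of the fields in $L^2_t\dot H^{1/2}_x$. It does not control the $L^4_{t,x}$ norm of $\nabla u$. We show that this norm is not needed: all quartic error terms can be written as $B\,\partial B'$, where $B$ and $B'$ are such products. The strategy of factoring quartic fluxes in this way appears in the work of Ifrim--Tataru \cite{IT} on one-dimensional cubic flows. Here the factorization comes from pointwise geometric identities, proved in Lemmas \ref{lem:null} and \ref{lem:energy}.

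\subsubsection{Large data}
To allow large energy we subtract a fixed smooth field $Z$ from $\nabla u$ in the Morawetz functional. This produces terms in the mass balance that are linear in $Z$ and too large to be absorbed. They cancel exactly; see \eqref{eq:cancel}.

\subsection{Notation}
Spatial indices take the values $1,2$ and are summed when repeated. Greek indices also take the value $0$, with $\partial_0=\partial_t$. We write $\|\cdot\|_p$ for the $L^p(\R^2)$ norm, $\langle\cdot,\cdot\rangle$ for the real $L^2$ pairing, and $\nabla^nu$ for the full tensor of derivatives of order $n$. Outside Section \ref{sec:LWP}, the constants $C$ and those implicit in $\lesssim$ and $O(\cdot)$ are absolute, and any dependence on a parameter is shown by a subscript.

We set $\vartheta(z)=z/|z|$ and, for $g\in L^1$,
\[
 \|g\|_*=\sup_{y\in\R^2}\Big|\int\vartheta(x-y)g(x)\,dx\Big|\le\|g\|_1 .
\]
For vector-valued $g$ we sum over the components. Finally, $X$ is the Banach space with norm $\|v\|_X=\|v\|_\infty+\sum_{n=1}^3\|\nabla^nv\|_2$. By Sobolev's embedding, $H^3\subset X$, the space $X$ is an algebra, and its elements are multipliers on $L^2$, $H^1$ and $H^2$.

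\medskip\noindent\textbf{Organization.}
Section \ref{sec:resc} turns \eqref{eq:SSM} into an equation with random coefficients. Sections \ref{sec:cov} and \ref{sec:Lyap} are deterministic and construct the Lyapunov functional. Theorem \ref{thm:LWP} is proved in Section \ref{sec:LWP}, which uses only Section \ref{sec:resc}. Theorems \ref{thm:gap} and \ref{thm:life} are proved in Section \ref{sec:gap}. The appendix contains a multiplier estimate.

\section{Rescaling transform}\label{sec:resc}

Let $G_k(t,x)$ be the skew-symmetric matrix defined by $G_kv=v\times h_k$.

\begin{definition}\label{def:sol}
A local solution of \eqref{eq:SSM} consists of a stopping time $\tau>0$ and an adapted process $u$ with paths in $C([0,\tau);H^\infty_Q)$ such that, almost surely, for all $t<\tau$,
\begin{equation}\label{eq:Ito}
 u(t)-u_0=\int_0^t\Big(u\times\Delta u+\frac12\sum_kG_k^2u\Big)ds+\sum_k\int_0^tG_ku\,d\beta_k\quad\text{in }L^2 .
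\end{equation}
\end{definition}

After localization by stopping times, \eqref{eq:Ito} holds in every $H^s$. Hence It\^o's formula applies on $[0,\tau)$ to continuous polynomials on $Q+H^s$.

We remove the stochastic integral by a rescaling (Doss--Sussmann) transform. This method is used in \cite{BRZ,HRSZ} for Schr\"odinger-type equations and in \cite{GLT} for the damped equation. Let $R$ solve
\[
 dR=\frac12\sum_kG_k^2R\,dt+\sum_kG_kR\,d\beta_k,\qquad R(0)=\mathrm{Id}.
\]
By (H), this is an affine equation for $R-\mathrm{Id}$ in each algebra $H^s$, $s\ge2$. It has a global adapted solution with $R-\mathrm{Id}\in C([0,\infty);H^\infty)$. It\^o's formula gives $R^TR=\mathrm{Id}$, so $R\in SO(3)$ by continuity. The matrices $R^T\partial_jR$ are therefore skew-symmetric, and
\[
 R^T(\partial_jR)\,v=A_j\times v
\]
for adapted processes $A_j$ with paths in $C([0,\infty);H^\infty)$.

\begin{proposition}[Equivalence via rescaling]\label{prop:resc}
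An adapted process $u$ with paths in $C([0,\tau);H_Q^\infty)$ is a local solution if and only if $v=R^Tu$ almost surely solves
\begin{equation}\label{eq:random}
 \partial_tv=v\times\Delta v+\Phi(v),\qquad v(0)=u_0,
\end{equation}
where
\[
 \Phi(v)=-2(A_j\cdot v)\partial_jv+v\times\big(\partial_jA_j\times v+A_j\times(A_j\times v)\big).
\]
\end{proposition}

\begin{proof}
We have $dR^T=\frac12\sum_kR^TG_k^2\,dt-\sum_kR^TG_k\,d\beta_k$. It\^o's product rule, applied to $R^Tu$ and conversely to $Rv$, shows that \eqref{eq:Ito} is equivalent to
\[
 \partial_tv=R^T(u\times\Delta u)=v\times R^T\Delta(Rv).
\]
Moreover,
\[
 R^T\Delta(Rv)=\Delta v+2A_j\times\partial_jv+\partial_jA_j\times v+A_j\times(A_j\times v).
\]
Since $v\cdot\partial_jv=0$, we have $v\times(A_j\times\partial_jv)=-(A_j\cdot v)\partial_jv$.
\end{proof}

The first order term in $\Phi$ is a real scalar transport term, so it causes no loss of derivatives.

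\section{Covariant framework}\label{sec:cov}

In this section $u$ is a solution of $\partial_tu=u\times\Delta u$ that is smooth in time with values in $H^\infty_Q$.

\subsection{Covariant derivatives and null identities}
A tangent field is an $\R^3$-valued function $f$ with $f\cdot u=0$. We set
\begin{equation}\label{eq:cov}
 \Pi Y=Y-(u\cdot Y)u,\qquad D_\alpha f=\Pi\partial_\alpha f,\qquad if=u\times f,\qquad
 f\bar g=f\cdot g+i\,f\cdot(u\times g).
\end{equation}
In any local frame $(e,u\times e)$ with $|e|=1$, tangent fields become complex functions and $f\bar g$ is the usual product. In particular, $(f\bar g)f'=(f'\bar g)f$. The operators $D_\alpha$ commute with $i$, and $\partial_\alpha(f\bar g)=D_\alpha f\,\bar g+f\,\overline{D_\alpha g}$. For every $\R^3$-valued $Y$,
\begin{equation}\label{eq:DPi}
 D_\alpha\Pi Y=\Pi\partial_\alpha Y-(u\cdot Y)\partial_\alpha u .
\end{equation}

Put $\psi_\alpha=\partial_\alpha u$, $\psi=(\psi_1,\psi_2)$ and $\phi=\psi_0$. The torsion and curvature identities of the sphere, and the equation, read
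\begin{equation}\label{eq:struct}
 D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad [D_\alpha,D_\beta]=iF_{\alpha\beta},\qquad
 F_{\alpha\beta}=\Im(\psi_\alpha\bar\psi_\beta),\qquad \phi=iD_l\psi_l ;
\end{equation}
see \cite[Section 2]{BIKT}. For a tangent field $f$ we write $N_f=(D_0-iD_lD_l)f$. Applying $D_\alpha$ to the last identity in \eqref{eq:struct} gives
\begin{equation}\label{eq:Npsi}
 N_{\psi_\alpha}=-F_{\alpha l}\psi_l .
\end{equation}
Commuting with one more derivative gives
\begin{equation}\label{eq:NDpsi}
 N_{D_m\psi_j}=-(\partial_mF_{jl})\psi_l-F_{jl}D_m\psi_l+iF_{0m}\psi_j-2F_{ml}D_l\psi_j-(\partial_lF_{ml})\psi_j .
\end{equation}

We call a tangent field \emph{null} if it is a linear combination, with absolute complex coefficients, of the fields $\partial_j(\psi_k\bar\psi_l)\,\psi_m$.

\begin{lemma}[Null identities]\label{lem:null}
We have
\begin{align}
 F_{0k}&=\partial_l\Re(\psi_l\bar\psi_k)-\tfrac12\partial_k|\psi|^2,\label{eq:n1}\\
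 D_k\psi_j\,\bar\psi_l-D_k\psi_l\,\bar\psi_j&=\partial_j(\psi_k\bar\psi_l)-\partial_l(\psi_k\bar\psi_j),\label{eq:n2}\\
 2iF_{jl}D_k\psi_m&=\partial_k(\psi_m\bar\psi_l)\psi_j-\partial_k(\psi_m\bar\psi_j)\psi_l
 +\big(\partial_j(\psi_l\bar\psi_k)-\partial_l(\psi_j\bar\psi_k)\big)\psi_m .\label{eq:n3}
\end{align}
Consequently, $F_{jl}D_k\psi_m$ and $N_{D_m\psi_j}$ are null fields.
\end{lemma}

\begin{proof}
Since $F_{0k}=\Re(D_l\psi_l\,\bar\psi_k)$, the first two identities follow from the product rule and $D_j\psi_k=D_k\psi_j$. Next,
\[
 \partial_k(\psi_m\bar\psi_l)\psi_j-\partial_k(\psi_m\bar\psi_j)\psi_l
 =(\psi_j\bar\psi_l-\psi_l\bar\psi_j)D_k\psi_m-\overline{\big(D_k\psi_j\,\bar\psi_l-D_k\psi_l\,\bar\psi_j\big)}\,\psi_m .
\]
Inserting \eqref{eq:n2} gives \eqref{eq:n3}. The last assertion follows from \eqref{eq:NDpsi}, \eqref{eq:n1} and \eqref{eq:n3}.
\end{proof}

\subsection{Modified energy}
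Write $\phi\bar\psi_l=a_l+ib_l$ with real $a_l$ and $b_l$, so that $b_l=F_{0l}$. Define
\[
 \cE(u)=\int\sum_l\big(|D_l\phi|^2-b_l^2\big)\,dx .
\]
Since $\phi=u\times\Delta u$, this is a functional of $u$ at a single time.

\begin{lemma}[Energy identity]\label{lem:energy}
We have $\displaystyle\frac{d}{dt}\cE(u)=6\int a_l\,\partial_l|\phi|^2\,dx$.
\end{lemma}

\begin{proof}
Let $q_l=\Im(D_l\phi\,\bar\phi)$. From $D_0\psi_l=D_l\phi$ we get $\partial_tb_l=\Im(D_0\phi\,\bar\psi_l)-q_l$. By \eqref{eq:Npsi}, $D_lD_l\phi=-i(D_0\phi+b_l\psi_l)$. Using also $D_0D_l\phi=D_lD_0\phi+ib_l\phi$, we find
\begin{align*}
 \frac d{dt}\int\sum_l|D_l\phi|^2
 &=\int\Big(-2\Re\big(D_0\phi\,\overline{D_lD_l\phi}\big)+2b_lq_l\Big)\\
 &=\int\big(2b_l\Im(D_0\phi\,\bar\psi_l)+2b_lq_l\big)=\int\big(2b_l\partial_tb_l+4b_lq_l\big).
\end{align*}
Thus $\frac d{dt}\cE=4\int b_lq_l$.

Now take real parts in the identity
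\[
 (\phi\bar\psi_l)(D_l\phi\,\bar\phi)=|\phi|^2D_l\phi\,\bar\psi_l .
\]
Since $\phi=iD_l\psi_l$, we have $\Re(\phi\,\overline{D_l\psi_l})=0$, and so $\Re(D_l\phi\,\bar\psi_l)=\partial_la_l$. This gives
\[
 \tfrac12a_l\partial_l|\phi|^2-b_lq_l=|\phi|^2\partial_la_l .
\]
An integration by parts yields $\int b_lq_l=\frac32\int a_l\partial_l|\phi|^2$.
\end{proof}

\subsection{Interaction Morawetz inequality}
Let $\Psi$ be a finite family of tangent fields that are $C^1$ in time with values in $H^\infty$. Define
\begin{gather*}
 \rho=\sum_{f\in\Psi}|f|^2,\qquad p_k=\sum_{f\in\Psi}\Im(D_kf\,\bar f),\\
 I=\iint\vartheta(x-y)\cdot p(x)\,\rho(y)\,dx\,dy,\qquad
 \cM=\sum_{f,g\in\Psi}\|f\bar g\|_{\dot H^{1/2}}^2,
\end{gather*}
and the source terms
\begin{equation}\label{eq:SK}
\begin{aligned}
 S&=2\sum_{f\in\Psi}\Re(N_f\bar f),\\
 K_k&=\sum_{f\in\Psi}\Big(F_{0k}|f|^2+2F_{lk}\Im(D_lf\,\bar f)+\Im\big(D_kf\,\overline{N_f}+D_kN_f\,\bar f\big)\Big).
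\end{aligned}
\end{equation}

\begin{lemma}[Covariant interaction Morawetz inequality]\label{lem:Mor}
We have
\[
 \frac{dI}{dt}\ge\pi\cM-C\big(\|\rho\|_1\|K\|_*+\|p\|_1\|S\|_*\big).
\]
\end{lemma}

\begin{proof}
The densities satisfy
\begin{equation}\label{eq:balance}
 \partial_t\rho+2\partial_lp_l=S,\qquad
 \partial_tp_k+2\partial_l\sum_f\Re(D_kf\,\overline{D_lf})-\tfrac12\partial_k\Delta\rho=K_k .
\end{equation}
The first identity is immediate. For the second, we use $D_0D_kf=D_kD_0f+iF_{0k}f$ to write
\[
 \partial_t\Im(D_kf\,\bar f)=F_{0k}|f|^2+\Im\big(D_kf\,\overline{N_f}+D_kN_f\,\bar f\big)
 +\partial_k\Re(D_lD_lf\,\bar f)-2\Re(D_lD_lf\,\overline{D_kf}),
\]
and we insert
\begin{align*}
 \Re(D_lD_lf\,\bar f)&=\tfrac12\Delta|f|^2-|Df|^2,\\
 \Re(D_lD_lf\,\overline{D_kf})&=\partial_l\Re(D_lf\,\overline{D_kf})-\tfrac12\partial_k|Df|^2-F_{lk}\Im(D_lf\,\bar f).
\end{align*}

Since $\int_{\mathbb S^1}\operatorname{sgn}(\omega\cdot z)\,\omega\,d\omega=4\vartheta(z)$, we have $I=\frac14\int_{\mathbb S^1}I_\omega\,d\omega$, where
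\[
 I_\omega=\iint\operatorname{sgn}(\omega\cdot(x-y))\,\omega\cdot p(x)\,\rho(y)\,dx\,dy .
\]
The sources in \eqref{eq:balance} contribute
\[
 \iint\vartheta(x-y)\cdot\big(K(x)\rho(y)+p(x)S(y)\big)\,dx\,dy
\]
to $dI/dt$. This is bounded by the error term in the statement.

To compute the remaining part of $dI_\omega/dt$, rotate coordinates so that $\omega=(1,0)$, and write $[g]=\int g\,dx_2$. By \eqref{eq:balance} and integration by parts, this part equals $\int J\,dx_1$, where
\[
 J=4[\rho]\sum_f[|D_1f|^2]+(\partial_1[\rho])^2-4[p_1]^2 .
\]
Fix $x_1$ and $f,g\in\Psi$. On the complex Hilbert space of $L^2$ tangent fields along the corresponding line, consider the operator
\[
 T_{fg}w=[w\bar g]\,D_1f+[w\,\overline{D_1g}]\,f .
\]
Its trace is $\partial_1[f\bar g]$, and
\[
 \|T_{fg}\|_{HS}^2=[|D_1f|^2][|g|^2]+[|f|^2][|D_1g|^2]+2\Re\big([D_1f\,\bar f][D_1g\,\bar g]\big).
\]
Since $\sum_f[D_1f\,\bar f]=\frac12\partial_1[\rho]+i[p_1]$, we obtain $J=2\sum_{f,g}\|T_{fg}\|_{HS}^2$. The rank of $T_{fg}$ is at most two, so $|\operatorname{tr}T_{fg}|^2\le2\|T_{fg}\|_{HS}^2$. By Plancherel's theorem, with $\widehat B(\xi)=\int e^{-ix\cdot\xi}B\,dx$,
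\[
 \int J\,dx_1\ge\sum_{f,g}\int|\partial_1[f\bar g]|^2\,dx_1=\frac1{2\pi}\sum_{f,g}\int_\R r^2\big|\widehat{f\bar g}(r\omega)\big|^2\,dr .
\]
The integral of the right-hand side over $\omega\in\mathbb S^1$ is $4\pi\cM$.
\end{proof}

\section{Lyapunov functional}\label{sec:Lyap}

\subsection{Setup}
Let $Z=(Z_1,Z_2)$ with time-independent $Z_j\in H^\infty(\R^2;\R^3)$. We set
\[
 \zeta_j=\Pi Z_j,\qquad f_j=\psi_j-\zeta_j=\Pi(\partial_ju-Z_j).
\]
From now on $\Psi$ is the family of the six fields $f_j$ and $D_j\psi_k$. With an absolute constant $\kappa>0$ chosen below, define
\[
 \cV_Z(u)=\cE(u)-\kappa I(u).
\]
The formulas \eqref{eq:cov} and $\phi=u\times\Delta u$ make sense without the constraint $|u|=1$. For $u\in X$ they give $\psi_j,f_j\in H^2$ and $D_j\psi_k,\phi\in H^1$. Hence $\rho$, $p$ and the density of $\cE$ lie in $L^1$. In this way $\cV_Z$ extends to a continuous polynomial on $X$, whose coefficients are bounded in terms of $\|Z\|_{H^2}$.

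For $\ve\in(0,1)$ we impose the conditions
\begin{gather}
 L\ge1,\qquad 0<\nu\le\ve^2L^{-2},\qquad \|\nabla^nZ\|_2\le L\nu^n\quad(0\le n\le3),\label{eq:hypZ}\\
 u\in H^\infty_Q,\qquad \|\nabla u-Z\|_2\le\ve,\qquad\|\nabla^3u\|_2\le\ve .\label{eq:hypu}
\end{gather}
Thus $Z$ may be large in $L^2$, but it varies on the long scale $1/\nu$.

\begin{proposition}[Almost monotonicity]\label{prop:Lyap}
There are absolute constants $\ve_0\in(0,1)$ and $\kappa>0$ such that \eqref{eq:hypZ} and \eqref{eq:hypu} with $\ve=\ve_0$ imply
\begin{align}
 \big|\cV_Z(u)-\|\nabla^3u\|_2^2\big|&\le\ve_0^2/8,\label{eq:V1}\\
 \cV_Z'(u)[u\times\Delta u]&\le C_L\nu^2,\label{eq:V2}
\end{align}
and, for every $h\in X$,
\begin{equation}\label{eq:V3}
 \big|\cV_Z'(u)[u\times h]\big|^2+\big|\cV_Z'(u)[(u\times h)\times h]\big|+\big|\cV_Z''(u)[u\times h,u\times h]\big|\le C_L\|h\|_X^2 .
\end{equation}
\end{proposition}

In the rest of this section we assume \eqref{eq:hypZ} and \eqref{eq:hypu}. Absolute constants do not depend on $\ve$.

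\begin{lemma}[Size of the fields]\label{lem:size}
We have $\|\psi\|_2\le2L$ and
\begin{gather}
 \|Z\|_4\lesssim L\nu^{1/2},\qquad\|Z\|_\infty\lesssim L\nu,\qquad\|\nabla Z\|_\infty\lesssim L\nu^2,\label{eq:Z}\\
 |D\zeta|\lesssim|\nabla Z|+|Z||\psi|,\label{eq:Dzeta}\\
 \|\psi\|_4+\|\psi\|_\infty+\sum_{f\in\Psi}\big(\|f\|_2+\|Df\|_2\big)\lesssim\ve,\label{eq:small}\\
 \big|\cE(u)-\|\nabla^3u\|_2^2\big|\lesssim\ve^3 .\label{eq:coerc}
\end{gather}
\end{lemma}

\begin{proof}
The bound for $\|\psi\|_2$ is the triangle inequality. The Gagliardo--Nirenberg inequalities give \eqref{eq:Z}, and \eqref{eq:DPi} gives \eqref{eq:Dzeta}. By interpolation, $\|\nabla u-Z\|_{H^2}\lesssim\ve$. Since $L\nu^{1/2}\le\ve$, it follows that
\[
 \|\nabla u\|_4+\|\nabla u\|_\infty+\|\nabla^2u\|_2+\|D\zeta\|_2\lesssim\ve .
\]
We have $D_j\psi_k=\Pi\partial_j\partial_ku$. Using \eqref{eq:DPi} and differentiating $|u|^2=1$, we get
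\[
 D_lD_j\psi_k=\partial_l\partial_j\partial_ku+O\big(|\nabla u||\nabla^2u|+|\nabla u|^3\big).
\]
The remainder is $O(\ve^2)$ in $L^2$. This proves \eqref{eq:small}. It also proves \eqref{eq:coerc}, because $|D_l\phi|=|D_lD_j\psi_j|$, $\|\nabla\Delta u\|_2=\|\nabla^3u\|_2$ and $\|b_l\|_2\le\|\phi\|_2\|\psi\|_\infty\lesssim\ve^2$.
\end{proof}

\subsection{Control of the source terms}
We now take $u$ as the initial value of a smooth deterministic Schr\"odinger map, which exists by Proposition \ref{prop:local} with $A=0$. All quantities and their time derivatives are evaluated at the initial time.

\begin{lemma}[Source estimate]\label{lem:source}
We have $\big|\frac d{dt}\cE\big|+\|S\|_*+\|K\|_*\le C\cM+C_L\nu^2$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $\cB$ be the class of linear combinations, with absolute coefficients, of the products $g\,\overline{g'}$ with $g,g'\in\{\psi_j,\zeta_j,D_j\psi_k\}$. It is closed under conjugation. It contains $a_l$, $|\phi|^2$, $F_{jl}$ and $\partial_j(\psi_k\bar\psi_l)$.

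By Lemma \ref{lem:size}, each of these fields $g$ satisfies $\|g\|_2+\|Dg\|_2\le C_L$, and $\|\zeta\|_\infty+\|D\zeta\|_\infty\le C_L\nu$. Hence every product with a factor $\zeta_j$ has $H^1$ norm at most $C_L\nu$. Since $\psi_j=f_j+\zeta_j$, we obtain
\begin{equation}\label{eq:B}
 \|B\|_{\dot H^{1/2}}^2\le C\cM+C_L\nu^2\qquad(B\in\cB).
\end{equation}
By Lemma \ref{lem:energy} and Plancherel's theorem, this proves the bound for $\frac d{dt}\cE$.

Call a function \emph{admissible} if its $\|\cdot\|_*$ norm is at most $C\cM+C_L\nu^2$. Functions of the following three types are admissible.
\begin{enumerate}
\item[(a)] The products $B\,\partial_kB'$ with $B,B'\in\cB$, by Lemma \ref{lem:mult} and \eqref{eq:B}.
\item[(b)] Functions that are $O\big((|Z|^2+|\nabla Z|)(|\psi|^2+|D\psi|^2)\big)$. Their $L^1$ norm is at most $C_L\nu^2$ by Lemma \ref{lem:size}.
\item[(c)] Functions that are $O(|Z||\psi|^4)$. Indeed, $\dot H^{1/2}\subset L^4$, so
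\[
 \int|Z||\psi|^4\le\big\||\psi|^2\big\|_4\,\|Z\|_\infty\|\psi\|_{8/3}^2\le\big\||\psi|^2\big\|_{\dot H^{1/2}}^2+C_L\nu^2 .
\]
\end{enumerate}
It remains to check that $S$ and $K$ in \eqref{eq:SK} are admissible. The terms $F_{0k}|f|^2$ are of type (a) by \eqref{eq:n1}. We treat the other terms separately for the two kinds of fields.

\medskip\noindent\textbf{$\bullet$ The fields $f=D_m\psi_j$.}
Let $N=(\partial B_0)\psi_n$, where $B_0=\psi_{n'}\bar\psi_{n''}$ and $\partial$ is a spatial derivative. Both $B_0$ and $\partial B_0$ belong to $\cB$. Therefore each of
\begin{align*}
 N\bar f&=(\partial B_0)(\psi_n\bar f),\\
 D_kN\,\bar f&=\partial_k(\partial B_0)\,(\psi_n\bar f)+(\partial B_0)(D_k\psi_n\,\bar f),\\
 N\,\overline{D_kf}&=(\partial B_0)\,\partial_k(\psi_n\bar f)-(\partial B_0)(D_k\psi_n\,\bar f)
\end{align*}
is a sum of terms of type (a). By linearity the same holds for every null field $N$. By Lemma \ref{lem:null}, the fields $N_f$ and $F_{lk}f$ are null. Since $F_{lk}D_lf\,\bar f$ is the conjugate of $(F_{lk}f)\overline{D_lf}$, all contributions of $f$ to $S$ and $K$ are admissible.

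\medskip\noindent\textbf{$\bullet$ The equation for $f_j$.}
By \eqref{eq:DPi}, $D_0\zeta_j=-(u\cdot Z_j)\phi$ and
\[
 D_lD_l\zeta_j=\Pi\Delta Z_j-2(u\cdot\partial_lZ_j)\psi_l-(Z_j\cdot\psi_l)\psi_l-(u\cdot Z_j)D_l\psi_l .
\]
The terms containing $u\cdot Z_j$ cancel in $N_{\zeta_j}$, because $\phi=iD_l\psi_l$. Together with \eqref{eq:Npsi}, this gives
\begin{equation}\label{eq:Nf}
 N_{f_j}=-F_{jl}\psi_l-ic_{jl}\psi_l+r_j,
\end{equation}
where
\[
 c_{jl}=\Re(\zeta_j\bar\psi_l)\in\cB,\qquad r_j=i\Pi\Delta Z_j-2i(u\cdot\partial_lZ_j)\psi_l .
\]
By \eqref{eq:DPi},
\[
 |Dr_j|\lesssim|\nabla^3Z|+|\nabla^2Z||\psi|+|\nabla Z|\big(|\psi|^2+|D\psi|\big).
\]
Hence \eqref{eq:hypZ} and Lemma \ref{lem:size} give $\|r_j\|_2+\|Dr_j\|_2\le C_L\nu^2$. The contributions of $r_j$ to $S$ and $K$ thus have $L^1$ norm at most $C_L\nu^2$.

\medskip\noindent\textbf{$\bullet$ The contribution of $f_j$ to $S$.}
We sum over $j$. Since $F_{jl}$ is antisymmetric,
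\begin{equation}\label{eq:cancel}
 \Re\big(-F_{jl}\psi_l\bar f_j\big)=F_{jl}c_{jl},\qquad
 \Re\big(-ic_{jl}\psi_l\bar f_j\big)=-F_{jl}c_{jl}-c_{jl}\Im(\psi_l\bar\zeta_j).
\end{equation}
The terms linear in $Z$ cancel. What remains is $O(|Z|^2|\psi|^2)$, which is of type (b).

\medskip\noindent\textbf{$\bullet$ The contribution of $f_j$ to $K$.}
Write $F=F_{12}$ and let $g\in\{\psi_m,f_m\}$. The function $FD_k\psi_j\,\bar g$ is a sum of terms of type (a), by \eqref{eq:n3}. By \eqref{eq:Dzeta},
\[
 |FD_k\zeta_j\,\bar g|\lesssim|\psi|^2\big(|\nabla Z|+|Z||\psi|\big)\big(|\psi|+|Z|\big).
\]
Since $\psi$ and $Z$ are bounded by absolute constants, this is covered by (b) and (c). Hence $FD_kf_j\,\bar g$ is admissible. Also, $(\partial_kF)\psi_l\bar f_j$ is of type (a). These observations deal with the term $F_{lk}\Im(D_lf_j\,\bar f_j)$ and with the part $-F_{jl}\psi_l$ of \eqref{eq:Nf}.

Finally, the part $-ic_{jl}\psi_l$ of \eqref{eq:Nf} contributes
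\[
 c_{jl}\Re\big(D_kf_j\,\bar\psi_l-D_k\psi_l\,\bar f_j\big)-(\partial_kc_{jl})\Re(\psi_l\bar f_j)
\]
to $K_k$. The last term is of type (a). The first term equals
\[
 c_{jl}\Re\big(D_k\psi_j\,\bar\psi_l-D_k\psi_l\,\bar\psi_j\big)
 -c_{jl}\Re\big(D_k\zeta_j\,\bar\psi_l-D_k\psi_l\,\bar\zeta_j\big).
\]
Here the first summand is of type (a) by \eqref{eq:n2}. The second is of type (b), by \eqref{eq:Dzeta} and $|c_{jl}|\le|Z||\psi|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Lyap}]
By \eqref{eq:small}, $\|\rho\|_1+\|p\|_1\lesssim\ve^2$. Lemmas \ref{lem:Mor} and \ref{lem:source} therefore give an absolute constant $C_0$ such that
\[
 \frac{d\cE}{dt}\le C_0\cM+C_L\nu^2,\qquad \frac{dI}{dt}\ge(\pi-C_0\ve^2)\cM-C_L\nu^2 .
\]
Take $\kappa=C_0$. If $C_0\ve^2\le2$, then $\frac d{dt}\cV_Z\le C_L\nu^2$, which is \eqref{eq:V2}.

By \eqref{eq:coerc} and $|I|\lesssim\ve^4$, the left-hand side of \eqref{eq:V1} is $O(\ve^3)$. Thus \eqref{eq:V1} and \eqref{eq:V2} both hold for a small absolute $\ve=\ve_0$.

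Finally, $\|u\|_X+\|Z\|_{H^2}\le C_L$. The first two derivatives of the polynomial $\cV_Z$ at $u$ are therefore bounded by $C_L$ as forms on $X$. Since $X$ is an algebra, \eqref{eq:V3} follows.
\end{proof}

\section{LWP and blow-up alternative}\label{sec:LWP}

We solve \eqref{eq:random} for a fixed path of $A=(A_1,A_2)$. In this section constants may depend on Sobolev indices, and on Sobolev norms of $A$ on the bounded time interval under consideration.

\begin{proposition}[Pathwise local theory]\label{prop:local}
Let $A\in C([0,\infty);H^\infty)$ and $u_0\in H^\infty_Q$. Then \eqref{eq:random} has a unique maximal solution $v\in C^1([0,T^*);H^\infty_Q)$. If $T^*<\infty$, then $\|\nabla v(t)\|_\infty$ is unbounded on $[0,T^*)$. For each $T$, the set of $A\in C([0,T];H^\infty)$ for which $v$ exists on $[0,T]$ is open, and $A\mapsto v\in C([0,T];H^\infty_Q)$ is continuous on it.
\end{proposition}

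\begin{proof}
\textbf{$\bullet$ Regularization.}
For $\delta\in(0,1]$ consider
\begin{equation}\label{eq:reg}
 \partial_tv=\delta(\Delta v+|\nabla v|^2v)+\partial_j(v\times\partial_jv)+\Phi(v),\qquad v(0)=u_0,
\end{equation}
and put $w=v-Q$. This system is strongly parabolic, because $\eta\cdot(\delta\eta+v\times\eta)=\delta|\eta|^2$. Moser's product and commutator estimates give, for integers $s\ge3$,
\[
 \frac d{dt}\|w\|_{H^s}^2+\delta\|\nabla w\|_{H^s}^2\le C\big(\delta,\|v\|_{W^{1,\infty}}\big)\big(1+\|w\|_{H^s}^2\big).
\]
The usual Friedrichs mollifier argument, as in \cite[Chapter 15]{Ta}, then gives a solution in $Q+H^\infty$ that can be continued while $\|w\|_{H^3}$ is bounded. The function $\chi=|v|^2-1$ vanishes initially and solves
\[
 \partial_t\chi=\delta\Delta\chi+2\delta|\nabla v|^2\chi-2(A_j\cdot v)\partial_j\chi .
\]
An $L^2$ estimate shows that $\chi=0$.

\medskip\noindent\textbf{$\bullet$ Uniform bounds.}
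We claim that sphere-valued solutions of \eqref{eq:reg} satisfy, uniformly in $\delta\in[0,1]$,
\begin{equation}\label{eq:Hs}
 \frac d{dt}\|w\|_{H^s}^2\le C\big(\|\nabla v\|_\infty\big)\big(1+\|w\|_{H^s}^2\big),\qquad s\ge3 .
\end{equation}
For the term $\delta|\nabla v|^2v$, we move one derivative onto $w$ and absorb the highest norm into the dissipation. For $\Phi(v)$, we use Moser's estimates and integrate by parts in the top order transport term.

It remains to bound $\int\partial_j\partial^av\cdot\partial^a(v\times\partial_jv)$ for multi-indices with $|a|=n\le s$. The term in which no derivative falls on the first factor $v$ vanishes. The other terms are integrals of determinants of three derivatives of $v$, of orders $n+1$, $n'$ and $n+1-n'$, with $1\le n'\le n$. Since $|v|=1$,
\[
 \det(Y_1,Y_2,Y_3)=(v\cdot Y_1)\det(v,Y_2,Y_3)+(v\cdot Y_2)\det(Y_1,v,Y_3)+(v\cdot Y_3)\det(Y_1,Y_2,v)
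\]
and, for every multi-index $b\ne0$,
\[
 v\cdot\partial^bv=-\frac12\sum_{0<b'<b}\binom b{b'}\partial^{b'}v\cdot\partial^{b-b'}v .
\]
Each determinant is thus a sum of products of $v$ with four derivatives of $v$, whose orders are positive and add up to $2n+2$. If one order is $n+1$, the others are at most $n-1$, and we integrate by parts once. With $g=\nabla v$, every resulting term is bounded by
\[
 \int\prod_{i=1}^{r}|\nabla^{n_i}g|,\qquad r\in\{4,5\},\quad n_i\le n-1,\quad\sum_in_i\le2(n-1).
\]
This is at most $C\|g\|_\infty^{r-2}\|g\|_{H^{n-1}}^2$. For $n=1$ that is clear. For $n\ge2$ it follows from H\"older's inequality and the Gagliardo--Nirenberg bounds
\[
 \|\nabla^{n_i}g\|_p\le C\|g\|_\infty^{1-2/p}\|g\|_{H^{n-1}}^{2/p},\qquad 2\le p\le2(n-1)/n_i .
\]
This proves \eqref{eq:Hs}. The case $s=3$ gives an existence time that depends only on $\|u_0-Q\|_{H^3}$ and $A$. Up to this time all Sobolev norms are bounded uniformly in $\delta$.

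\medskip\noindent\textbf{$\bullet$ Differences.}
Let $v$ and $\tilde v$ be sphere-valued solutions with parameters $(\delta,A)$ and $(\tilde\delta,\tilde A)$, and let $z=v-\tilde v$. The difference of the leading terms is $v\times\Delta z+z\times\Delta\tilde v$. We have
\[
 \langle z-\Delta z,v\times\Delta z\rangle=-\langle z,\partial_jv\times\partial_jz\rangle,\qquad
 \|z\times\Delta\tilde v\|_{H^1}\le C\|z\|_{H^1}.
\]
Integrating by parts in the transport term, we obtain
\begin{equation}\label{eq:diff}
 \frac d{dt}\|z\|_{H^1}^2\le C\big(\|z\|_{H^1}^2+\delta^2+\tilde\delta^2+\|A-\tilde A\|_{H^3}^2\big),
\end{equation}
where $C$ depends on the $H^6$ norms of $v-Q$, $\tilde v-Q$, $A$ and $\tilde A$. By interpolation with \eqref{eq:Hs}, the solutions of \eqref{eq:reg} converge in every $H^s$ as $\delta\to0$. This gives existence. Uniqueness follows from \eqref{eq:diff}, and the blow-up alternative follows from \eqref{eq:Hs}.

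Finally, suppose that $v$ exists on $[0,T]$. Let $A^n\to A$ in $C([0,T];H^\infty)$, with corresponding solutions $v^n$. As long as $\|\nabla v^n-\nabla v\|_\infty\le1$, estimate \eqref{eq:Hs} bounds all norms of $v^n$ uniformly in $n$. On that time interval, \eqref{eq:diff} and interpolation give $v^n-v\to0$ uniformly in every $H^s$. For large $n$ the value $1$ is therefore never attained. Hence $v^n$ exists on $[0,T]$ and converges to $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LWP}]
Apply Proposition \ref{prop:local} to each path of $A$, and set $\tau^*=T^*$ and $u=Rv$. By the last assertion of that proposition, $\{\tau^*>t\}\in\mathcal F_t$ and $v$ is adapted. Existence and uniqueness now follow from Proposition \ref{prop:resc}. The blow-up alternative carries over because $|\partial_ju-R\partial_jv|\le|A_j|$.
\end{proof}

\section{Energy gap and lifespan}\label{sec:gap}

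Let $u$ be the maximal solution of \eqref{eq:SSM}, and let $\ve_0$ be the constant from Proposition \ref{prop:Lyap}.

\subsection{Continuation near a fixed profile}

\begin{proposition}[Continuation criterion]\label{prop:cont}
Let $t_0\ge0$ and $Z\in H^\infty$ be deterministic. Then the event
\begin{equation}\label{eq:event}
 \big\{t_0<\tau^*<\infty\ \text{ and }\ \|\nabla u(t)-Z\|_2<\ve_0\text{ for all }t\in[t_0,\tau^*)\big\}
\end{equation}
has probability zero.
\end{proposition}

\begin{proof}
Let $L=1+\sum_{s=0}^3\|\nabla^sZ\|_2$. For $\lambda=2^n\ge L^2\ve_0^{-2}$, define
\[
 u^\lambda(x)=u(x/\lambda),\qquad Z^\lambda(x)=\lambda^{-1}Z(x/\lambda),\qquad \cV_n(u)=\cV_{Z^\lambda}(u^\lambda).
\]
Then $Z^\lambda$ satisfies \eqref{eq:hypZ} with $\nu=\lambda^{-1}$. Moreover,
\begin{gather*}
 \|\nabla u^\lambda-Z^\lambda\|_2=\|\nabla u-Z\|_2,\qquad\|\nabla^3u^\lambda\|_2=4^{-n}\|\nabla^3u\|_2,\\
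 (u\times\Delta u)(\cdot/\lambda)=\lambda^2\,u^\lambda\times\Delta u^\lambda,\qquad
 \|h_k(\cdot/\lambda)\|_X\le\|h_k\|_X\lesssim\|h_k\|_{H^3}.
\end{gather*}
It\^o's formula on $[0,\tau^*)$ reads
\begin{align*}
 d\cV_n(u)={}&\cV_n'(u)[u\times\Delta u]\,dt+\frac12\sum_k\big(\cV_n'(u)[G_k^2u]+\cV_n''(u)[G_ku,G_ku]\big)dt\\
 &+\sum_k\cV_n'(u)[G_ku]\,d\beta_k .
\end{align*}
Put $\theta(t)=1+\sum_k\|h_k(t)\|_{H^3}^2$. Suppose that at time $t$
\begin{equation}\label{eq:region}
 \|\nabla u-Z\|_2\le\ve_0,\qquad\|\nabla^3u\|_2\le4^n\ve_0 .
\end{equation}
Then Proposition \ref{prop:Lyap} applies to $u^\lambda$, and the factor $\nu^2$ in \eqref{eq:V2} cancels the factor $\lambda^2$. Hence the drift of $\cV_n(u)$ and the density of its quadratic variation are both bounded above by $C_L\theta(t)$, uniformly in $n$.

Fix $T>t_0$ and define the stopping times
\begin{align*}
 \sigma&=T\wedge\inf\{t\ge t_0:\ t\ge\tau^*\text{ or }\|\nabla u(t)-Z\|_2\ge\ve_0\},\\
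 \sigma_n&=\sigma\wedge\inf\{t\in[t_0,\sigma):\ \|\nabla^3u(t)\|_2\ge4^n\ve_0\}.
\end{align*}
Condition \eqref{eq:region} holds on $[\sigma_{n-1},\sigma_n)$. Set
\[
 \Theta_n=\int_{\sigma_{n-1}}^{\sigma_n}\theta\,dt,\qquad
 m_n=\sum_k\int_{\sigma_{n-1}}^{\sigma_n}\cV_n'(u)[G_ku]\,d\beta_k .
\]
It\^o's isometry gives $\mathbb E\,m_n^2\le C_L\,\mathbb E\,\Theta_n$.

On the event $\Lambda_n=\{t_0<\sigma_{n-1},\ \sigma_n<\sigma\}$, the norm $\|\nabla^3u^\lambda\|_2$ equals $\ve_0/4$ at time $\sigma_{n-1}$ and $\ve_0$ at time $\sigma_n$. By \eqref{eq:V1}, on this event
\[
 \tfrac12\ve_0^2\le\cV_n(u(\sigma_n))-\cV_n(u(\sigma_{n-1}))\le C_L\Theta_n+m_n .
\]
The inequalities of Markov and Chebyshev give $\PP(\Lambda_n)\le C_L\,\mathbb E\,\Theta_n$. The intervals $[\sigma_{n-1},\sigma_n)$ are disjoint, so
\[
 \sum_n\PP(\Lambda_n)\le C_L\int_0^T\theta\,dt<\infty .
\]
By the Borel--Cantelli lemma, almost surely only finitely many $\Lambda_n$ occur.

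On the intersection of \eqref{eq:event} with $\{\tau^*<T\}$, we have $\sigma=\tau^*$, and $\|\nabla u\|_2$ is bounded on $[t_0,\tau^*)$. Since $\|\nabla u\|_\infty\lesssim\|\nabla u\|_2+\|\nabla^3u\|_2$, Theorem \ref{thm:LWP} shows that $\|\nabla^3u\|_2$ is unbounded there. Thus $\Lambda_n$ occurs for all large $n$, and the intersection is a null set. Now let $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

\begin{lemma}[Evolution of the energy distance]\label{lem:y}
Let $Z\in H^\infty$ and $y=\|\nabla u-Z\|_2^2$. On $[0,\tau^*)$ we have $dy=\eta\,dt+dm$, where $m$ is a continuous local martingale with $m(0)=0$, and
\begin{align*}
 |\eta|&\le2\|\nabla u\|_2\|\nabla\partial_jZ_j\|_2+C\big(1+\|\nabla u\|_2^2+\|Z\|_2^2\big)\gamma,\\
 \frac{d\langle m\rangle}{dt}&\le C\big(1+\|\nabla u\|_2^2+\|Z\|_2^2\big)^2\gamma .
\end{align*}
\end{lemma}

\begin{proof}
We have $\langle\nabla u,\nabla(u\times\Delta u)\rangle=0$ and $u\times\Delta u=\partial_l(u\times\partial_lu)$. It\^o's formula therefore gives
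\begin{align*}
 \eta&=-2\langle\partial_l\partial_jZ_j,u\times\partial_lu\rangle
 +\sum_k\big(\langle\nabla u-Z,\nabla(G_k^2u)\rangle+\|\nabla(G_ku)\|_2^2\big),\\
 dm&=2\sum_k\langle\nabla u-Z,\nabla(G_ku)\rangle\,d\beta_k .
\end{align*}
The bounds follow from $\|\nabla(G_k^nu)\|_2\lesssim(1+\|\nabla u\|_2)(\|h_k\|_\infty+\|\nabla h_k\|_2)^n$ for $n=1,2$.
\end{proof}

We now prove the theorem. Take $Z=0$ in Lemma \ref{lem:y}. The drift of $\log(1+E(u))$ and the density of its quadratic variation are bounded in absolute value by $C\gamma$. Hence $E(u(t))$ has a finite limit as $t\uparrow\tau^*$, almost surely on $\{\tau^*<\infty\}$. We work on this event from now on.

In \eqref{eq:Ito} we have
\[
 \|u\times\Delta u\|_{H^{-1}}\le\|\nabla u\|_2,\qquad\|G_ku\|_2\le\|h_k\|_2,\qquad\|G_k^2u\|_2\le\|h_k\|_\infty\|h_k\|_2 .
\]
Therefore $u(t)-Q$ converges in $H^{-1}$. Since its gradient is bounded in $L^2$, it is bounded in $H^1$. It thus converges in $L^2$ and weakly in $H^1$ to some $u^*-Q$. By weak convergence,
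\[
 \ell^2:=\lim_{t\uparrow\tau^*}\|\nabla u(t)-\nabla u^*\|_2^2=\lim_{t\uparrow\tau^*}E(u(t))-E(u^*).
\]

Fix a countable set $\mathcal Z\subset H^\infty$ that is dense in $L^2$. If $\ell<\ve_0$, there is $Z\in\mathcal Z$ with $\|Z-\nabla u^*\|_2<\ve_0-\ell$. Then the event \eqref{eq:event} occurs for this $Z$ and some rational $t_0$. By Proposition \ref{prop:cont}, the union of these countably many events is a null set. This proves \eqref{eq:gap}. \qed

\subsection{Proof of Theorem \ref{thm:life}}

Let $Z=\nabla u_0-P_{\ge\mu}\nabla u_0$. Then
\[
 \|Z\|_2\le M,\qquad\|\nabla\partial_jZ_j\|_2\le\mu^2M,\qquad y(0)\le\ve_0^2/4 .
\]
Let $\sigma=\tau^*\wedge\inf\{t<\tau^*:y(t)\ge\ve_0^2\}$. Before time $\sigma$ we have $\|\nabla u\|_2\le M+1$, so Lemma \ref{lem:y} gives
\[
 \int_0^{T\wedge\sigma}|\eta|\,dt\le C_M\big(\mu^2T+\Gamma(T)\big),\qquad\langle m\rangle_{T\wedge\sigma}\le C_M\Gamma(T).
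\]
Put $c_1=\ve_0^2/(8C_M)$, and suppose that $\mu^2T\le c_1$ and $\Gamma(T)\le c_1$.

By Proposition \ref{prop:cont} with $t_0=0$, we have $\sigma<\tau^*$ almost surely on $\{\tau^*\le T\}$. On this event $y(\sigma)=\ve_0^2$, and hence $m(\sigma)\ge\ve_0^2/2$. The exponential martingale inequality yields
\[
 \PP(\tau^*\le T)\le\exp\Big(-\frac{\ve_0^4}{8C_M\Gamma(T)}\Big).
\]
This gives \eqref{eq:life} with $c=\min\{c_1\log2,\ \ve_0^4/(8C_M)\}$. If $\Gamma(T)>c_1$, the right-hand side of \eqref{eq:life} exceeds $1$ and there is nothing to prove. For the last assertion, take $\mu=0$ and $M=1$, and let $T\to\infty$. \qed

\appendix

\section{A multiplier estimate}

\begin{lemma}\label{lem:mult}
For $B,B'\in H^1(\R^2)$ we have $\|B\,\partial_kB'\|_*\lesssim\|B\|_{\dot H^{1/2}}\|B'\|_{\dot H^{1/2}}$.
\end{lemma}

\begin{proof}
By translation invariance and Plancherel's theorem, it suffices to show that $\|\vartheta B\|_{\dot H^{1/2}}\lesssim\|B\|_{\dot H^{1/2}}$. We use the formula
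\[
 \|B\|_{\dot H^{1/2}}^2=C\iint\frac{|B(x)-B(y)|^2}{|x-y|^3}\,dx\,dy .
\]
Since $|\vartheta(x)-\vartheta(y)|\le2\min\{1,|x-y|/|x|\}$, we have
\[
 \int\frac{|\vartheta(x)-\vartheta(y)|^2}{|x-y|^3}\,dy\lesssim\frac1{|x|}.
\]
Therefore
\[
 \|\vartheta B\|_{\dot H^{1/2}}^2\lesssim\|B\|_{\dot H^{1/2}}^2+\int\frac{|B(x)|^2}{|x|}\,dx .
\]
Hardy's inequality $\||x|^{-1/2}B\|_2\lesssim\|B\|_{\dot H^{1/2}(\R^2)}$ completes the proof.
\end{proof}

\end{document}
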